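\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbf T}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\un}[1]{\|#1\|_{\mathrm u}}

\begin{document}
\title[Rational dilation up to similarity]{Rational Dilation up to Similarity on Gromov Hyperbolic Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subseteq\C^m$ be a bounded convex domain whose Kobayashi distance is Gromov hyperbolic, for example a smooth convex domain of finite type. We prove that every commuting tuple having $\overline\Omega$ as a spectral set is similar to a tuple with a normal boundary dilation. The similarity is bounded in terms of $\Omega$ alone. The same holds for the unit ball of $\ell_p^m$, $1\le p<\infty$, and for contractive homomorphisms of the algebra of a smooth strongly pseudoconvex domain.
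\end{abstract}
\maketitle

Von Neumann's inequality \cite{vn} says that the closed unit disc controls the functional calculus of every contraction. The theory of spectral sets asks what such control implies on other compact sets. We use the terminology of Arveson \cite{wa}.

Let $X\subseteq\C^m$ be compact and let $\Rat(X)$ be the algebra of rational functions without poles on $X$. Let $\T=(T_1,\dots,T_m)$ be a commuting tuple on a Hilbert space $\mathcal H$ with joint spectrum in $X$. The set $X$ is a \emph{spectral set} for $\T$ if $\|f(\T)\|\le\|f\|_X$ for all $f\in\Rat(X)$. It is a \emph{complete $K$-spectral set} if
\[
\|F(\T)\|\le K\|F\|_X\qquad\text{for all }F\in M_n(\Rat(X))\text{ and all }n\ge1 .
\]
By Arveson's theorem, this holds with $K=1$ exactly when $\T$ has a \emph{normal boundary dilation}. This means that the functional calculus of $\T$ is a compression of that of a normal tuple with spectrum in the Shilov boundary. By Paulsen's theorem \cite{p84}, it holds with constant $K$ exactly when $S\T S^{-1}$ has such a dilation for some $S$ with $\|S\|\|S^{-1}\|\le K$.

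The rational dilation problem asks whether a spectral set is always a complete $1$-spectral set. The answer is yes for the disc \cite{bn}, the bidisc \cite{ta}, the annulus \cite{ja} and the symmetrized bidisc \cite{ay}. It is no for triply connected planar domains \cite{ahr,dm}, for the tridisc \cite{sp}, and for every norm ball of dimension at least three \cite{p92,pi03}. Mandal and Ray \cite{mr} recently showed that it is no for the tetrablock. Further domains from $\mu$-synthesis followed \cite{gmpp,two}.

The Parrott-like homomorphisms used in \cite{sp,p92,mr} see only first derivatives at one point, so their completely bounded norms are controlled by the dimension. They do not decide whether the obstruction to a dilation survives a change of inner product. We say that \emph{rational dilation holds up to similarity} on $X$ if there is a $K$ such that $X$ is a complete $K$-spectral set whenever it is a spectral set. The closest earlier result is that of Douglas and Paulsen \cite{dp}, who proved this for smooth finitely connected planar domains. They use that the real parts of the algebra have finite codimension in the continuous functions on the boundary, which is false for the domains below when $m\ge2$. Moreover, no argument that uses only the boundedness of the functional calculus can succeed, by Pisier's solution of the Halmos problem \cite{pi97}.

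Our main result solves the similarity problem for a large class of domains in every dimension. It needs no symmetry, no smoothness and no lower bound on the Levi form.

\begin{thm}\label{main}
Let $\Omega\subseteq\C^m$ be one of the following.
\begin{itemize}
\item[(a)] A bounded convex domain that is Gromov hyperbolic in the Kobayashi distance.
\item[(b)] A bounded convex domain with $C^\infty$ boundary of finite type.
\item[(c)] The open unit ball of $\ell_p^m$, where $1\le p<\infty$.
\end{itemize}
There is a constant $K=K(\Omega)$ such that, whenever $\overline\Omega$ is a spectral set for a commuting tuple $\T$, it is a complete $K$-spectral set for $\T$. Consequently, $S\T S^{-1}$ has a normal boundary dilation for some $S$ with $\|S\|\|S^{-1}\|\le K$.
\end{thm}

Write $A(D)$ for the algebra of functions continuous on $\overline D$ and holomorphic in $D$.

\begin{thm}\label{spc}
Let $D$ be a bounded strongly pseudoconvex domain with $C^\infty$ boundary. There is a constant $K=K(D)$ such that every contractive unital homomorphism $\rho:A(D)\to\mathcal B(\mathcal H)$ satisfies $\|\rho\|_{\rm cb}\le K$.
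\end{thm}

The proof has three steps.
\begin{itemize}
\item[(i)] We attach a rational bump function $\varphi_j$ to each point of a lattice in $\Omega$, and construct a reproducing kernel that is divisible by these bumps with a bounded quotient. The tools here are known: affine normalization of convex domains \cite{fr}, the weighted formulas of Berndtsson and Andersson \cite{ba,an}, and lattice sums in the manner of Coifman and Rochberg \cite{cr}.
\item[(ii)] If a smaller copy of $\overline\Omega$ is spectral for $\T$, we show that a fixed multiple of $\sum_j\varphi_j(\T)^*\varphi_j(\T)$ can be subtracted from the inner product, and $\overline\Omega$ remains spectral. This is where exact contractivity is used. The perturbation of a bounded function by bumps with suitable signs is borrowed from the construction of inner functions \cite{al,lo}.
\item[(iii)] We deduce a maximum principle. Once the supremum of $\|F(\T)\|$ over all admissible $\T$ is large compared with $\|F\|_\Omega$, adding the next dyadic scale to $F$ cannot increase it. Thus the losses at different scales do not accumulate.
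\end{itemize}
Section~\ref{s1} collects the geometry and isolates the one property of $\Omega$ that we need. Section~\ref{s2} carries out (i). Section~\ref{s3} carries out (ii) and (iii) and proves both theorems.

\section{Preliminaries and notations}\label{s1}

Throughout, $\Omega\subseteq\C^m$ is a bounded convex domain containing $0$. The letters $C$ and $c$ denote positive constants that depend only on $\Omega$ and may change from line to line.

\subsection{The universal norm}
A compact convex set $X$ is polynomially convex. By the Oka--Weil theorem, every function holomorphic near $X$ lies in the uniform closure $P(X)$ of the polynomials. Hence $X$ is a spectral set for $\T$ as soon as $\|f(\T)\|\le\|f\|_X$ for polynomials $f$. The functional calculus then extends to a contractive homomorphism of $P(X)$.

For an $M_n$-valued polynomial $F$ put
\[
\un F=\sup\{\|F(\T)\|:\overline\Omega\text{ is a spectral set for }\T\}.
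\]
This is a norm. It is finite, being at most the sum of the supremum norms of the entries. Our goal is the inequality $\un F\le K\|F\|_\Omega$ with $K$ independent of $n$.

\subsection{A metric on a convex domain}
Let $\delta$ be $1$ minus the Minkowski functional of $\Omega$. It is concave, $0<\delta\le1$ on $\Omega$, and $\delta(\lambda z)=1-\lambda+\lambda\delta(z)$ for $0\le\lambda\le1$. For $z\in\Omega$ the set
\[
B_z=\{v\in\C^m:z+\omega v\in\Omega\text{ whenever }|\omega|\le1\}
\]
is the open unit ball of a norm $|\cdot|_z$. Let $d(z,w)$ be the infimum of $\int|\gamma'(s)|_{\gamma(s)}\,ds$ over piecewise $C^1$ paths $\gamma$ in $\Omega$ from $w$ to $z$. Put $c_0=\sup_{\xi\in\partial\Omega}|\xi|_0$.

\begin{lem}\label{metric}
Let $z,w\in\Omega$, $v\ne0$ and $0\le\lambda\le1$.
\begin{itemize}
\item[(i)] $\delta(z)\le(1+|z-w|_w)\delta(w)$ and $|v|_z\le|v|_0/\delta(z)$.
\item[(ii)] The functions $z\mapsto\log|v|_z$ and $\log\delta$ are $1$-Lipschitz for $d$.
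\item[(iii)] $1+|z-w|_w\le e^{d(z,w)}$. If $|z-w|_w<1$, then $d(z,w)\le-\log(1-|z-w|_w)$.
\item[(iv)] $d(z,\lambda z)\le c_0\log\bigl(\delta(\lambda z)/\delta(z)\bigr)$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that $x=ty+(1-t)b$ with $y\in\Omega$, $b\in\overline\Omega$ and $0<t\le1$. By convexity, $B_x\supseteq tB_y$ and $\delta(x)\ge t\delta(y)$.

Let $a=|z-w|_w>0$. The points $w\pm(z-w)/a$ lie in $\overline\Omega$. So the observation applies to $(x,y,t)=(w,z,(1+a)^{-1})$ and, if $a<1$, to $(z,w,1-a)$. It also applies to $(z,0,\delta(z))$. This gives (i). It also shows that for $a<1$ both $\delta(z)/\delta(w)$ and $|v|_w/|v|_z$ lie in $[1-a,1+a]$, and (ii) follows by integration along paths.

If $\gamma$ has unit speed and starts at $w$, then $|\gamma'(s)|_w\le e^s$ by (ii). This gives the first part of (iii). The second part, and (iv), follow by integrating along the straight segment.
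\end{proof}

\subsection{Expanding domains}
\begin{defn}
We call $\Omega$ \emph{expanding} if there are $C_0\ge1$ and $\alpha>0$ such that
\[
|v|_{\lambda z}\le C_0\Bigl(\frac{\delta(z)}{\delta(\lambda z)}\Bigr)^{\alpha}|v|_z
\qquad(z\in\Omega,\ v\in\C^m,\ 0\le\lambda\le1).
\]
\end{defn}

We take the name from Wang and Zimmer \cite{wz}, who use a condition of this kind to prove Gromov hyperbolicity. We need the implication in the other direction, and we prove it below. The definition will be used only through the next lemma.

\begin{lem}\label{E}
Put $E(z,w)=(1+|z-w|_w)^2\delta(w)/\delta(z)$. Then $E\ge1$. If $\Omega$ is expanding, there is $\beta>0$ such that $e^{d(z,w)}\le CE(z,w)^\beta$ for all $z,w\in\Omega$.
\end{lem}

\begin{proof}
Let $D=1+|z-w|_w$. By Lemma~\ref{metric}(i) we have $E\ge D\ge1$, and clearly $E\ge\delta(w)/\delta(z)$. Put $t=\min\{1,(2C_0D)^{1/\alpha}\delta(w)\}$. Choose $\lambda\in[0,1]$ with $\delta(\lambda w)=t$, taking $\lambda=0$ if $t=1$. Then $|\lambda z-\lambda w|_{\lambda w}\le1/2$, so $d(\lambda z,\lambda w)\le\log2$ and $\delta(\lambda z)\le2t$. By Lemma~\ref{metric}(iv),
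\[
d(z,w)\le c_0\log\frac{2t}{\delta(z)}+\log2+c_0\log\frac t{\delta(w)}
\le C+c_0\Bigl(1+\frac2\alpha\Bigr)\log E.\qedhere
\]
\end{proof}

\begin{prop}\label{gromov}
If $\Omega$ is Gromov hyperbolic in the Kobayashi distance, then $\Omega$ is expanding.
\end{prop}

\begin{proof}
On a convex domain, the Kobayashi--Royden length of $v$ at $z$ lies between $\frac12|v|_z$ and $|v|_z$ \cite{gr}. Hence the proper geodesic space $(\Omega,d)$ is Gromov hyperbolic. By Lemma~\ref{metric}(ii) and (iv), the segments $[0,z]$, parametrized by $\log(1/\delta)$, are quasi-geodesics with uniform constants. Triangles are thin and quasi-geodesics are stable \cite[III.H.1]{bh}. So there is $M$ such that, for all $z$ and $w$, each point of $[0,z]$ is within $M$ of $[0,w]$ or within $M+d(z,w)$ of $z$.

Put $M'=M+c_0(M+1)$. We claim that for every $R\ge0$ and $\lambda\in[0,1]$,
\begin{equation}\label{fellow}
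d(z,w)\le R,\quad 1-\lambda\ge e^{M+2R+1}\delta(w)\quad\Longrightarrow\quad d(\lambda z,\lambda w)\le M'.
\end{equation}
Indeed, $\delta(\lambda z)\ge1-\lambda\ge e^{M+R+1}\delta(z)$, so $d(\lambda z,z)>M+R$. Thus $d(\lambda z,w')\le M$ for some $w'\in[0,w]$. Both $\delta(\lambda z)$ and $\delta(\lambda w)$ lie in $[1-\lambda,2(1-\lambda)]$. Hence $|\log(\delta(w')/\delta(\lambda w))|\le M+1$, and Lemma~\ref{metric}(iv) proves the claim.

Now let $\varepsilon=e^{-M'}/4$, $R=\log(1/\varepsilon)$ and $L=e^{M+2R+1}$. Suppose that $\delta(w)\le\varepsilon/L$ and $|v|_w=1$, and put $\lambda=1-L\delta(w)\ge1-\varepsilon$. For $|\omega|=1$, the point $z=w+(1-\varepsilon)\omega v$ satisfies $d(z,w)\le R$. By \eqref{fellow}, $|v|_{\lambda z}\le e^{M'}|v|_{\lambda w}$. Therefore
\[
\lambda w+\omega\Bigl(\lambda(1-\varepsilon)+\frac{4\varepsilon}{|v|_{\lambda w}}\Bigr)v\in\overline\Omega\qquad\text{for all }|\omega|=1 .
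\]
It follows that $|v|_{\lambda w}\le\vartheta:=(1-4\varepsilon)/(1-2\varepsilon)<1$.

So the step $w\mapsto\lambda w$ multiplies $\delta$ by a factor in $[L,L+1]$ and shrinks every norm by at least $\vartheta$. Any radial segment, traversed inwards, consists of such steps followed by a piece on which $\delta$ changes by a bounded factor. That piece has bounded length. Thus $\Omega$ is expanding with $\alpha=\log(1/\vartheta)/\log(L+1)$.
\end{proof}

\begin{prop}\label{lp}
For $1\le p<\infty$, the open unit ball of $\ell_p^m$ is expanding.
\end{prop}

\begin{proof}
For $a,b\in\C$ let $r(a,b)=|a+b|^p-|a|^p-p|a|^{p-2}\re(\bar ab)$, where the last term is omitted if $a=0$. Put $h(a,b)=|b|^2(|a|+|b|)^{p-2}$, with $h(a,0)=0$. Convexity and Taylor's formula give $0\le r\le Ch$. The mean of $r(a,\omega b)$ over $|\omega|=1$ is homogeneous of degree $p$, is positive for $b\ne0$, and is asymptotic to $\frac{p^2}4|a|^{p-2}|b|^2$ as $b\to0$ with $a\neq0$. So this mean is at least $c\,h(a,b)$. Hence, uniformly for $\|\xi\|_p=1$,
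\[
\mu_\xi(v):=\max_{|\omega|=1}\|\xi+\omega v\|_p^p-1
\asymp\Bigl|\sum_{\xi_a\ne0}|\xi_a|^{p-2}\bar\xi_av_a\Bigr|+\sum_ah(\xi_a,v_a).
\]
In particular, $\mu_\xi(Lv)\le CL^{p+2}\mu_\xi(v)$ for $L\ge1$.

Now $|v|_{(1-s)\xi}\le1$ if and only if $\mu_\xi(v/(1-s))\le(1-s)^{-p}-1$, and the right side lies between $s$ and $Cs$ for $s\le1/2$. Let $s\le t\le1/2$ and $L=c(t/s)^{1/(p+2)}$ with $c$ small. If $L\ge1$, we obtain $|v|_{(1-t)\xi}\le2L^{-1}|v|_{(1-s)\xi}$. In the remaining ranges $\delta$ changes by a bounded factor, and Lemma~\ref{metric}(ii) and (iv) apply.
\end{proof}

\subsection{Weights}
Fix $z\in\Omega$ and consider forms in the variable $w$. Let $\iota$ be contraction with $2\pi i\sum_a(w_a-z_a)\partial/\partial w_a$, and let $\nabla=\iota-\bar\partial$. This is an antiderivation and $\nabla^2=0$. A \emph{weight} is a smooth form $g=g_0+\dots+g_m$ on $\Omega$, with $g_k$ of bidegree $(k,k)$, such that $\nabla g=0$ and $g_0(z)=1$. Products of weights are weights. If $Q$ is a smooth $(1,0)$-form and $1+\iota Q$ has no zeros, then $(1+\nabla Q)^{-N}$ is a weight.

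\begin{fact}[\cite{ba,an}]\label{weights}
If $g$ is a weight with compact support and $f$ is holomorphic in $\Omega$, then $f(z)=\int fg_m$. If $\chi\in C_c^\infty(\Omega)$ equals $1$ near $z$, then $\chi-\bar\partial\chi\wedge U$ is a weight. Here $U$ is the full Bochner--Martinelli form, which is smooth on $\C^m\setminus\{z\}$ and satisfies $\nabla U=1$ there.
\end{fact}

\section{Construction of a localized reproducing formula}\label{s2}

From now on $\Omega$ is expanding. Put $A=4m+4$ and fix an integer $q\ge\max\{1,\beta A\}$, with $\beta$ as in Lemma~\ref{E}.

\subsection{The lattice and the bumps}
Let $\{w_j\}$ be a maximal subset of $\Omega$ with mutual distances at least $1/10$. Write $\delta_j=\delta(w_j)$, $d_{ij}=d(w_i,w_j)$ and $V_j=w_j+\frac12B_{w_j}$. By Lemma~\ref{metric}(iii), the sets $w_j+\frac18B_{w_j}$ cover $\Omega$, the sets $w_j+\frac1{30}B_{w_j}$ are disjoint, and $d(w,w_j)\le\log2$ on $V_j$.

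If $d(z,w_j)\le R$, then $w_j+\frac1{30}B_{w_j}$ lies in $z+e^{R+1}B_z$ and has volume at least $ce^{-2mR}\vol B_z$. So there are at most $Ce^{4mR}$ such $j$. Hence the $V_j$ have bounded overlap, and
\begin{equation}\label{sum}
\sum_je^{-(4m+1)d(z,w_j)}\le C\qquad(z\in\Omega).
\end{equation}
By the Schur test, the matrix $(e^{-(4m+1)d_{ij}})$ is bounded on $\ell_2$. The measure $d\tau(w)=d\vol(w)/\vol B_w$ satisfies $\tau(V_j)\le C$.

Let $\mathcal L_j$ be the compact set of complex linear functionals $\ell$ with $\re\ell(z-w_j)\le1$ for all $z\in\Omega$. By the Hahn--Banach theorem, $|v|_{w_j}=\max_{\ell\in\mathcal L_j}|\ell(v)|$. Choose $\ell_{j1},\dots,\ell_{jm}\in\mathcal L_j$ whose determinant has maximal modulus. By Cramer's rule, every $\ell\in\mathcal L_j$ is a combination of them with coefficients of modulus at most $1$. Thus
\begin{equation}\label{frame}
\max_a|\ell_{ja}(v)|\le|v|_{w_j}\le m\max_a|\ell_{ja}(v)|.
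\end{equation}
Define
\[
\psi_j(z)=\prod_{a=1}^m\bigl(2-\ell_{ja}(z-w_j)\bigr)^{-1}.
\]
If $\re\zeta\le1$, then $|2-\zeta|\ge\max\{1,(1+|\zeta|)/4\}$. So $\psi_j$ has neither poles nor zeros on $\overline\Omega$. On that set $|\psi_j|\le1$ and
\begin{equation}\label{psi}
c\,(1+|z-w_j|_{w_j})^{-m}\le|\psi_j(z)|\le C\,(1+|z-w_j|_{w_j})^{-1}.
\end{equation}

For $0<\eta<1$ put
\[
X_\eta=(1-\eta)\overline\Omega=\{z\in\Omega:\delta(z)\ge\eta\},\qquad
\varphi_j=\Bigl(\frac{\eta\,\psi_j^2}{\delta_j}\Bigr)^q .
\]
No constant below depends on $\eta$. By \eqref{psi} and Lemma~\ref{E},
\begin{equation}\label{phi}
|\varphi_j(z)|\le C\Bigl(\frac\eta{\delta(z)}\Bigr)^qE(z,w_j)^{-q}
\le C\Bigl(\frac\eta{\delta(z)}\Bigr)^qe^{-Ad(z,w_j)}\qquad(z\in\Omega).
\end{equation}

\subsection{The kernel}
\begin{prop}\label{kernel}
There is a continuous function $\mathcal K$ on $\overline\Omega\times\Omega$ with $\mathcal K(\cdot,w)\in\Rat(\overline\Omega)$ and
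\begin{equation}\label{Kbound}
|\mathcal K(z,w)|\le C|\psi_j(z)|^{4q}\qquad(z\in\overline\Omega,\ w\in V_j),
\end{equation}
such that every bounded holomorphic function $f$ on $\Omega$ satisfies
\[
f=\int_\Omega f(w)\,\mathcal K(\cdot,w)\,d\tau(w).
\]
The integral converges absolutely in $P(X_\eta)$ for each $\eta$.
\end{prop}

\begin{proof}
Put $N=4qm$. Choose $\chi_j\in C_c^\infty(V_j)$ with $0\le\chi_j\le1$, with $\chi_j=1$ on $w_j+\frac18B_{w_j}$, and with $|d\chi_j(v)|\le C|v|_{w_j}$. Define
\[
Q_{ja}=\frac{\chi_j\,d\ell_{ja}}{8\pi i},\qquad
\mu_{ja}=1+\iota Q_{ja}=1+\tfrac14\chi_j(w)\,\ell_{ja}(w-z).
\]
For $z\in\overline\Omega$ and $w\in V_j$ we have $\re\ell_{ja}(z-w)\le3/2$. Hence $\re\mu_{ja}\ge1/2$ everywhere. Since $(\bar\partial Q_{ja})^2=0$, the locally finite product
\[
g=\bigwedge_{j,a}(1+\nabla Q_{ja})^{-N}
=\bigwedge_{j,a}\bigl(\mu_{ja}^{-N}+N\mu_{ja}^{-N-1}\bar\partial Q_{ja}\bigr)
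\]
is a weight for each $z\in\Omega$. Define $\mathcal K$ by $g_m=\mathcal K(z,w)\,d\tau(w)$.

Fix $w$. Only boundedly many factors differ from $1$ at $w$, and each form $\bar\partial Q_{ja}$ has size at most $C$ with respect to $|\cdot|_w$. There is an index $j$ with $\chi_j(w)=1$. For this $j$ we have $|\mu_{ja}|\ge c(1+|\ell_{ja}(w-z)|)$, so \eqref{frame} gives $\prod_a|\mu_{ja}|\ge c(1+|z-w|_w)$. Thus every component of $g$ has size at most $C(1+|z-w|_w)^{-N}$ with respect to $|\cdot|_w$. In particular,
\[
|\mathcal K(z,w)|\le C(1+|z-w|_w)^{-N}.
\]
For $w\in V_j$ we have $1+|z-w_j|_{w_j}\le2(1+|z-w|_w)$, so \eqref{Kbound} follows from \eqref{psi}.

By Lemma~\ref{metric}(i), $|\mathcal K(z,w)|\le C(\delta(w)/\delta(z))^N$ and $\vol B_w\ge c\,\delta(w)^{2m}$. As $N>2m$, the integral converges absolutely in $P(X_\eta)$.

Finally, fix $z\in\Omega$ and a small $\varepsilon>0$. Choose $\chi\in C_c^\infty(\{\delta>\varepsilon\})$ with $0\le\chi\le1$, equal to $1$ on $\{\delta\ge2\varepsilon\}$, and with gradient $O(1/\varepsilon)$. Fact~\ref{weights} gives
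\[
f(z)=\int\chi fg_m-\int f\,\bar\partial\chi\wedge(U\wedge g)_{m,m-1}.
\]
By Lemma~\ref{metric}(i), the Euclidean size of $g_k$ on the support of $\bar\partial\chi$ is $O(\varepsilon^{N-2k})$. Only $k\le m-1$ occurs in the last integral, which is therefore $O(\varepsilon^{N-2m+1})$. Let $\varepsilon\to0$.
\end{proof}

\subsection{Operator estimates}
Suppose that $X_\eta$ is a spectral set for $\T$. We write $\Phi_j$ for $\varphi_j(\T)$ and also for $I_n\otimes\varphi_j(\T)$. The constants in the next lemma do not depend on $n$.

\begin{lem}\label{est}
Let $f:\Omega\to M_n$ be bounded and holomorphic, and let $x,y\in\C^n\otimes\mathcal H$.
\begin{itemize}
\item[(i)] If $\|f(w)\|\le e^{2d(w,w_j)}$ for some $j$ and all $w$, then
\[
\|f(\T)\Phi_jx\|\le C\sum_ie^{-(A-2)d_{ij}}\|\Phi_ix\|.
\]
\item[(ii)] If $\|f(w)\|\le(\eta/\delta(w))^{2q}$ for all $w$, then
\[
|\langle f(\T)x,y\rangle|\le C\sum_i\|\Phi_ix\|\,\|\Phi_i^*y\|.
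\]
\end{itemize}
\end{lem}

\begin{proof}
Let $h:\Omega\to M_n$ be bounded and holomorphic. By Proposition~\ref{kernel}, $h(\T)=\int h(w)\otimes\mathcal K(\T,w)\,d\tau(w)$. For $w\in V_i$ we can write $\mathcal K(\cdot,w)=\psi_i^{2q}\,b\,\psi_i^{2q}$, where $b$ is a scalar rational function with $\|b\|_\Omega\le C$. Since $b$ is scalar, $\|h(w)\otimes b(\T)\|\le C\|h(w)\|$. Also $\|\psi_i(\T)\|\le1$ and $\psi_i^{2q}=(\delta_i/\eta)^q\varphi_i$. The $V_i$ cover $\Omega$ and have bounded $\tau$-measure, so
\begin{align*}
\|h(\T)x\|&\le C\sum_i\|h\|_{V_i}(\delta_i/\eta)^q\,\|\Phi_ix\|,\\
|\langle h(\T)x,y\rangle|&\le C\sum_i\|h\|_{V_i}(\delta_i/\eta)^{2q}\,\|\Phi_ix\|\,\|\Phi_i^*y\|.
\end{align*}
For (i), use the first inequality with $h=f\varphi_j$. By \eqref{phi}, this function satisfies $\|h\|_{V_i}\le C(\eta/\delta_i)^qe^{-(A-2)d_{ij}}$. For (ii), use the second inequality with $h=f$.
\end{proof}

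\section{Renorming and solution of the similarity problem}\label{s3}

\begin{prop}\label{renorm}
There is $\gamma>0$, depending only on $\Omega$, with the following property. If $X_\eta$ is a spectral set for $\T$, then
\[
R:=I-\gamma\sum_j\Phi_j^*\Phi_j\ge\tfrac12I,
\]
and $\overline\Omega$ is a spectral set for $R^{1/2}\T R^{-1/2}$.
\end{prop}

\begin{proof}
Let $\theta$ be a scalar polynomial with $\|\theta\|_\Omega<1$. Put $u=1-|\theta|$, $\theta_j=\theta(w_j)$ and $u_j=u(w_j)$. The Schwarz--Pick lemma on the affine discs through $z$ gives $|d\theta_z(v)|\le2u(z)|v|_z$. Integrating along paths, we obtain
\begin{equation}\label{harnack}
u(z)\le e^{2d(z,w)}u(w),\qquad|\theta(z)-\theta(w)|\le e^{2d(z,w)}u(w).
\end{equation}
In particular, $|1-\bar\theta_j\theta(z)|\le3e^{2d(z,w_j)}u(z)$. Fix $x\in\mathcal H$ and put $x_j=\Phi_jx$.

\textbf{A lower bound for the defect of $\theta(\T)$.} For a finite set of indices $J$ and signs $\epsilon_j=\pm1$, put
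\[
b=c_1\sum_{j\in J}\epsilon_j\varphi_j,\qquad\sigma=c_1\sum_{j\in J}\epsilon_j\bar\theta_j\varphi_j .
\]
By \eqref{sum} and \eqref{phi}, we can fix $c_1>0$, depending only on $\Omega$, so that on $X_\eta$
\[
|\sigma|\le\tfrac12,\qquad
|b-\theta\sigma|\le c_1\sum_j|1-\bar\theta_j\theta|\,|\varphi_j|\le\tfrac12u .
\]
It follows that
\[
\Bigl|\frac{\theta+b}{1+\sigma}\Bigr|=\Bigl|\theta+\frac{b-\theta\sigma}{1+\sigma}\Bigr|\le|\theta|+u=1\qquad\text{on }X_\eta .
\]
Since $X_\eta$ is a spectral set, $\|(\theta+b)(\T)x\|^2\le\|(1+\sigma)(\T)x\|^2$. Averaging over the signs gives
\[
\|\theta(\T)x\|^2+c_1^2\sum_{j\in J}\|x_j\|^2\le\|x\|^2+c_1^2\sum_{j\in J}|\theta_j|^2\|x_j\|^2 .
\]
As $J$ is arbitrary and $1-|\theta_j|^2\ge u_j$, we conclude that
\begin{equation}\label{lower}
\|x\|^2-\|\theta(\T)x\|^2\ge c_1^2\sum_ju_j\|x_j\|^2 .
\end{equation}
The case $\theta=0$ shows that $\sum_j\Phi_j^*\Phi_j$ converges strongly and is at most $c_1^{-2}I$.

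\textbf{An upper bound for the localized defects.} Since $\theta(\T)$ is a contraction,
\begin{align*}
\|x_j\|^2-\|\theta(\T)x_j\|^2&\le2\|x_j\|\bigl(\|x_j\|-\|\theta(\T)x_j\|\bigr)\\
&\le2\|x_j\|\bigl(u_j\|x_j\|+\|(\theta-\theta_j)(\T)x_j\|\bigr).
\end{align*}
By \eqref{harnack}, Lemma~\ref{est}(i) applies to $f=(\theta-\theta_j)/u_j$, and $u_j\le e^{d_{ij}}\sqrt{u_iu_j}$. As $A-3=4m+1$, the Schur test gives
\begin{equation}\label{upper}
\begin{aligned}
\sum_j\bigl(\|x_j\|^2-\|\theta(\T)x_j\|^2\bigr)
&\le C\sum_{i,j}e^{-(A-3)d_{ij}}\sqrt{u_iu_j}\,\|x_i\|\|x_j\|\\
&\le C_1\sum_ju_j\|x_j\|^2 .
\end{aligned}
\end{equation}

\textbf{Conclusion.} Take $\gamma=c_1^2\min\{1/2,1/C_1\}$. Then $R\ge I/2$. Since $\Phi_j$ commutes with $\theta(\T)$, inequalities \eqref{lower} and \eqref{upper} give $\theta(\T)^*R\,\theta(\T)\le R$. This says that $\|\theta(R^{1/2}\T R^{-1/2})\|\le1$, as required.
\end{proof}

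The next statement is the maximum principle announced in the introduction. Its point is that $\un F$ appears on the right with constant exactly $1$.

\begin{prop}\label{max}
There is $C_*$, depending only on $\Omega$, with the following property. Let $0<\eta<1$ and $M>0$. Let $F$ and $f$ be $M_n$-valued polynomials with
\[
\|F\|_\Omega\le M,\qquad\|f(w)\|\le M\bigl(\eta/\delta(w)\bigr)^{2q}\quad(w\in\Omega).
\]
Then $H(z)=(F+f)((1-\eta)z)$ satisfies $\un H\le\max\{\un F,\,C_*M\}$.
\end{prop}

\begin{proof}
We may assume that $M=1$. Put $\kappa=\max\{\un F,C_*\}$, with $C_*$ to be chosen. We must show that $\|(F+f)(\T)\|\le\kappa$ whenever $X_\eta$ is a spectral set for $\T$. Let $x,y\in\C^n\otimes\mathcal H$ be unit vectors, and put
\[
a^2=\sum_j\|\Phi_jx\|^2,\qquad b^2=\sum_j\|\Phi_j^*y\|^2 .
\]
By Proposition~\ref{renorm}, $\|F(R^{1/2}\T R^{-1/2})\|\le\kappa$. Written out, this gives
\[
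\|F(\T)x\|^2-\gamma\sum_j\|F(\T)\Phi_jx\|^2\le\kappa^2(1-\gamma a^2).
\]
By Lemma~\ref{est}(i) and the Schur test, the sum on the left is at most $C_2a^2$. If $C_*^2\ge2C_2$, we obtain $\|F(\T)x\|^2\le\kappa^2(1-\gamma a^2/2)$. Hence
\begin{equation}\label{col}
\|F(\T)x\|\le\kappa\bigl(1-\tfrac\gamma4a^2\bigr).
\end{equation}

Now take transposes with respect to orthonormal bases. The tuple $\T^t$ has the same spectral sets as $\T$, and $F(\T)^t=F^t(\T^t)$. So $\un{F^t}=\un F$, and clearly $\|F^t\|_\Omega=\|F\|_\Omega$. Applying \eqref{col} to $F^t$, $\T^t$ and the conjugate vector $\bar y$ gives
\[
\|F(\T)^*y\|\le\kappa\bigl(1-\tfrac\gamma4b^2\bigr).
\]
Lemma~\ref{est}(ii) and the Cauchy--Schwarz inequality give $|\langle f(\T)x,y\rangle|\le C_3ab$. Therefore
\[
|\langle(F+f)(\T)x,y\rangle|\le\kappa-\tfrac{\gamma\kappa}4\max\{a,b\}^2+C_3ab .
\]
This is at most $\kappa$ provided that also $C_*\ge4C_3/\gamma$.
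\end{proof}

\begin{thm}\label{expanding}
If $\Omega$ is expanding, there is $K$ such that $\un G\le K\|G\|_\Omega$ for all matrix-valued polynomials $G$.
\end{thm}

\begin{proof}
Assume that $\|G\|_\Omega\le1$ and put $k=2q$. For $s\in\mathbb R$ let $S_sG(z)=G(e^{-s}z)$.

\textbf{Radial differences.} By Lemma~\ref{metric}(i), $|w|_w\le c_0/\delta(w)$. So $e^\zeta w\in\Omega$ for complex $\zeta$ with $|\zeta|\le c\,\delta(w)$. Cauchy's estimate gives $\|\mathcal R^kG(w)\|\le C\delta(w)^{-k}$, where $\mathcal R=\sum_az_a\partial/\partial z_a$. We have $I-S_t=\int_0^tS_s\mathcal R\,ds$, and $\delta(e^{-s}w)\ge\delta(w)$ for $s\ge0$. Hence
\begin{equation}\label{diff}
\|S_s(I-S_t)^kG(w)\|\le C\bigl(t/\delta(w)\bigr)^k\qquad(s,t\ge0,\ w\in\Omega).
\end{equation}

\textbf{Induction on scales.} For $l\ge0$ and $t=2^{-l}$ define
\begin{align*}
F_l&=S_{-t}\bigl(I-(I-S_{2t})^k\bigr)G=\sum_{i=1}^k(-1)^{i+1}\binom kiS_{(2i-1)t}G,\\
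f_l&=S_{-t}\bigl((I-S_{2t})^k-(I-S_t)^k\bigr)G=\sum_{i=1}^k\binom kiS_{(i-1)t}(I-S_t)^kG .
\end{align*}
Then $F_{l+1}=S_{t/2}(F_l+f_l)$ and $\|F_l\|_\Omega\le2^k$. Put $\eta=1-e^{-t/2}$, so that $\eta\ge t/4$. By \eqref{diff}, $\|f_l(w)\|\le C(\eta/\delta(w))^k$. Proposition~\ref{max} now gives a constant $C_4$, depending only on $\Omega$, such that
\[
\un{F_{l+1}}\le\max\{\un{F_l},C_4\}\qquad(l\ge0).
\]

\textbf{The first scale and the limit.} For $s\ge1$, apply Proposition~\ref{max} with $F=0$, $f=G$, $\eta=1-e^{-s}\ge1/2$ and $M=2^k$. This gives $\un{S_sG}\le2^kC_*$, and so $\un{F_0}\le4^kC_*$. Hence $\un{F_l}\le K:=\max\{4^kC_*,C_4\}$ for all $l$.

The part of $F_l$ that is homogeneous of degree $\nu$ equals that of $G$ multiplied by $e^{\nu t}(1-(1-e^{-2\nu t})^k)$, and this factor tends to $1$. Thus $F_l\to G$ in a fixed finite-dimensional space of polynomials. Therefore $\un G\le K$.
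\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
After a translation, $0\in\Omega$. Zimmer \cite{zi} proved that a bounded convex domain with $C^\infty$ boundary is Gromov hyperbolic in the Kobayashi distance if and only if it has finite type in the sense of D'Angelo. So (b) is a case of (a). By Propositions~\ref{gromov} and~\ref{lp}, $\Omega$ is expanding in all three cases. Theorem~\ref{expanding} gives $\|F(\T)\|\le K\|F\|_\Omega$ for matrix-valued polynomials, and hence for all $F\in M_n(\Rat(\overline\Omega))$ by approximation. The last assertion follows from the theorems of Paulsen and Arveson quoted in the introduction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spc}]
By Forn{\ae}ss's theorem \cite{fo}, a neighbourhood of $\overline D$ has a holomorphic embedding $e$ onto a closed submanifold $Y$ of some $\C^m$ with the following property. There is a smooth bounded strongly convex domain $\Omega$ such that $e(D)=Y\cap\Omega$ and $Y$ meets $\partial\Omega$ transversally. By Henkin's extension theorem \cite{he}, there is a bounded linear map $\mathcal E:A(D)\to A(\Omega)$ with $(\mathcal Ef)\circ e=f$. Since $\mathcal E$ takes values in a commutative $C^*$-algebra, $\|\mathcal E\|_{\rm cb}=\|\mathcal E\|$.

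The map $\tilde\rho(f)=\rho(f\circ e)$ is a contractive unital homomorphism of $A(\Omega)=P(\overline\Omega)$. Theorem~\ref{main}(b) gives $\|\tilde\rho\|_{\rm cb}\le K(\Omega)$. As $\rho=\tilde\rho\circ\mathcal E$, we obtain $\|\rho\|_{\rm cb}\le K(\Omega)\|\mathcal E\|$.
\end{proof}

Blecher and Paulsen \cite{bp} (see also \cite[Chapter~18]{p02}) showed that the supremum of $\|\rho(F)\|$ over all contractive unital homomorphisms is the infimum of the products of the norms in factorizations of the form below. Our theorems therefore say that matrix-valued holomorphic functions are built from scalar ones with bounded loss.

\begin{cor}
Let $D$ be a domain as in Theorem~\ref{main} or Theorem~\ref{spc}, with constant $K$. Every $F\in M_n(A(D))$ with $\|F\|_D<1/K$ can be written as
\[
F=C_0D_1C_1\cdots D_rC_r ,
\]
where the $C_i$ are constant rectangular contractions and the $D_i$ are diagonal matrices with entries in the closed unit ball of $A(D)$.
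\end{cor}

\begin{rem}
Theorem~\ref{main} cannot be improved in two natural directions. First, $K=1$ is impossible in case (c) when $m\ge3$, by \cite{p92,pi03}. Second, the spectral set hypothesis cannot be relaxed to $\|f(\T)\|\le(1+\varepsilon)\|f\|_\Omega$. Indeed, by \cite{pi97} there is an operator $T$ that satisfies this inequality on the disc and is not similar to a contraction. In case (c), the tuple $(T,0,\dots,0)$ then satisfies the relaxed inequality, and $\overline\Omega$ is not a complete $K$-spectral set for it for any $K$.

The method does not cover the polydisc or the tetrablock, whose boundaries contain analytic discs. We have made no attempt to find the best value of $K$.
\end{rem}

\end{document}
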